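# Non-uniqueness for the wave equation on domains with growing cracks

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dal Maso and Larsen proved that the wave equation has a solution on any domain with a growing crack. We show that this solution need not be unique. In every dimension $d\ge2$, and for every elastic or Maxwell viscoelastic material, there is a small, slow crack with $C^\infty$ profile and $C^\infty$ law of motion that carries a nonzero bounded-energy solution with zero data. For the plane wave equation, uniqueness can fail even among solutions that obey the local conservation law of energy. In the other direction, we prove uniqueness for a crack moving along a single $C^{1,1}$ hypersurface below the Rayleigh speed, with no further regularity of the motion. This speed threshold is sharp.

## 1. Introduction

### 1.1. The problem

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be bounded and open. A *crack* is an increasing family $(\Gamma_t)_{0\le t\le T}$ of relatively closed Lebesgue-null subsets of $\Omega$. We study

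$$\ddot u-\operatorname{div}(\mathbb AEu-\mathcal Ku)=f-\operatorname{div}F\quad\text{in }\Omega\setminus\Gamma_t,\qquad \mathcal Ku(t)=\int_0^te^{\tau-t}\,\mathbb VEu(\tau)\,d\tau,$$

with the natural Neumann condition on the crack. In the *scalar case* $u$ is real valued and $Eu=\nabla u$. In the *elastic case* $u$ takes values in $\mathbb R^d$ and $Eu$ is the symmetric gradient. The tensor $\mathbb A(x)$ is symmetric, uniformly positive definite and Lipschitz, and $\mathbb V(x)$ is bounded and measurable.

Taking $\mathbb V=0$ gives the wave equation and elastodynamics. Taking $\mathbb A=\mathbb C+\mathbb V$ gives the Maxwell model of Cianci and Dal Maso [4].

Let $H=L^2(\Omega)$, with norm $\|\cdot\|$, and put $a(u,v)=(\mathbb AEu,Ev)$. Boundary conditions on $\partial\Omega$ are encoded in a closed subspace $V$ of
$$\{u\in H:Eu\in L^2(\Omega\setminus\Gamma_T)\},\qquad \|u\|_V^2=\|u\|^2+\|Eu\|^2.$$
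We require that $V$ contain all elements with compact support in $\Omega$ and be stable under multiplication by $C_c^\infty(\mathbb R^d)$. This covers Dirichlet, Neumann and mixed conditions. Put
$$V_t=\{u\in V:Eu\in L^2(\Omega\setminus\Gamma_t)\}.$$
These are the usual $H^1$ spaces in the scalar case, and in the elastic case whenever Korn's inequality holds.

The data are $u^0\in V_0$, $u^1\in H$, $f\in L^2(0,T;H)$ and $F\in H^1(0,T;L^2)$. A *solution* is a function $u\in L^2(0,T;V)\cap H^1(0,T;H)$ with $u(t)\in V_t$ a.e., $u(0)=u^0$, and

$$\int_0^T\big[a(u,\varphi)-(\dot u,\dot\varphi)\big]dt=(u^1,\varphi(0))+\int_0^T\big[(f,\varphi)+(F+\mathcal Ku,E\varphi)\big]dt \tag{1}$$

for every $\varphi\in C^1([0,T];V)$ that vanishes near $T$ and satisfies $\varphi(t)\in V_t$ for all $t$. Mollification over past times preserves the constraint $\varphi(t)\in V_t$, so this agrees with the formulation in [4].

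A *null solution* is a solution with all data zero. We write
$$e_u(t)=\|u(t)\|_V+\|\dot u(t)\|,\qquad |(v,w)|^2=a(v,v)+\|w\|^2,\qquad \mathcal E_u(t)=|(u(t),\dot u(t))|^2,$$
and say that $u$ has *bounded energy* if $e_u\in L^\infty(0,T)$.

### 1.2. Previous results

Existence for arbitrary growing cracks of finite surface measure is due to Dal Maso and Larsen [5]. It was extended by Dal Maso and Toader [8], by Tasso [14] for elasticity, and by Sapio [13] for the model with memory. In [5], uniqueness is proved only for the damped equation. To my knowledge, the undamped case has remained open since then.

The known uniqueness theorems rest on a regular change of variables that freezes the crack. See Nicaise and Sändig [12], Dal Maso and Lucardesi [7], Caponi [1], and [8]; the result with memory is [4]. For plane elasticity and viscoelasticity, [6] and [3] assume a $C^{3,1}$ path, a piecewise $C^{3,1}$ tip motion, and a speed below $\frac12\sqrt\lambda$, where $\lambda$ is the ellipticity constant.

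In the mechanics literature, Freund and Clifton [10] obtained uniqueness for sub-Rayleigh plane cracks using the classical near-tip asymptotics.

### 1.3. New results

Write $x=(x_1,x')$. The main theorem answers the general uniqueness question in the negative.

**Theorem 1.** *Consider the scalar or the elastic case, with any $d\ge2$, $\mathbb A$ and $\mathbb V$ as above. Let $0\in\Omega$, $0<t_*<T$ and $\varepsilon>0$. There are $h,s\in C^\infty(\mathbb R)$, with $h=0$ on $(-\infty,0]$, $h>0$ on $(0,\infty)$, $s=0$ on $(-\infty,t_*]$ and $\dot s\ge0$, such that the crack*
$$\Gamma_t=\{x:\ 0\le x_1\le s(t),\ |x'|=h(x_1)\} \tag{2}$$
*has the following properties.*

1. *Its diameter, its $\mathcal H^{d-1}$ measure and the speed of its front are less than $\varepsilon$.*
2. *It carries a nonzero null solution with bounded energy, which vanishes on $[0,t_*]$.*

*Property 2 also holds for $K_t\cup\Gamma_t$, where $K_t\subset\{x_1\le0\}$ is any crack that is constant for $t\ge t_*$.*

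By linearity, uniqueness then fails for all data. Since the solution vanishes on $[0,t_*]$, the sense in which initial conditions are imposed is irrelevant.

The solution in Theorem 1 gains energy at time $t_*$, so one might hope that an energy condition restores uniqueness. Neither the usual energy inequality nor local energy conservation does.

**Theorem 2.** *Consider $\ddot u=\Delta u$ in a plane domain $\Omega$. There are a crack of finite length, a time $t_*\in(0,T)$, and two distinct solutions with the same data, with $f=0$ and $F=0$, such that both satisfy:*

- *$\mathcal E_u(t)=\mathcal E_u(0)$ for all $t\ne t_*$, and $\mathcal E_u(t_*)\le\mathcal E_u(0)$;*
- *$\partial_t\frac12(\dot u^2+|\nabla u|^2)=\operatorname{div}(\dot u\nabla u)$ in $\mathcal D'((0,T)\times\Omega)$.*

For the positive result, define the *Rayleigh speed* of a constant tensor $\mathbb A_0$ by
$$c_R(\mathbb A_0)^2=\inf_{0\ne z\in H^1(\{x_d>0\})}\frac{\int\mathbb A_0Ez\cdot Ez}{\int|\partial_1z|^2}. \tag{3}$$
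It equals $1$ for the Laplacian. For isotropic elasticity it is the classical speed of surface waves.

Call a crack *sub-Rayleigh* if every $(t_0,x_0)\in[0,T]\times\overline\Omega$ has a neighbourhood in which one of the following holds.

**(i)** $\Gamma_t$ does not depend on $t$.

**(ii)** We have $x_0\in\Omega$ and, in suitable orthonormal coordinates centred at $x_0$,
$$\Gamma_t=\{x_d=\gamma(x_1,\dots,x_{d-1}),\ \ x_1\le s(t,x_2,\dots,x_{d-1})\}. \tag{4}$$
Here $\gamma\in C^{1,1}$, $\gamma(0)=0$ and $\nabla\gamma(0)=0$. The function $s:[0,T]\times\mathbb R^{d-2}\to\mathbb R$ is upper semicontinuous, and for some $0<c<c_R(\mathbb A(x_0))$,
$$0\le s(t',\cdot)-s(t,\cdot)\le c\,(t'-t)\qquad\text{for }t<t'. \tag{5}$$

**Theorem 3.** *For a sub-Rayleigh crack, in the scalar or elastic case and for any $\mathbb V$, problem (1) has exactly one solution for all data.*

The velocity of the front need only be measurable, and for $d\ge3$ the front need not be continuous in space.

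Theorems 1 and 3 meet in a simple example. Take $d=2$ and let $K_t$ be a segment ending at the origin along the negative axis. The crack of Theorem 1 is then a straight crack that branches tangentially into the two $C^\infty$ curves $x_2=\pm h(x_1)$. For small $\varepsilon$, uniqueness holds for either branch alone and fails for their union.

The speed bound in Theorem 3 cannot be raised.

**Theorem 4.** *Consider plane elasticity with $\mathbb A$ constant and isotropic, with shear speed $c_S$, and any $\mathbb V$. If $0\in\Omega$ and $c_R<c<c_S$, the crack $\Gamma_t=\Omega\cap\{x_2=0,\ x_1\le ct\}$ carries a nonzero null solution with bounded energy.*

It is classical that the energy flux into the tip is negative in this range of speeds [9]. Theorem 4 is the corresponding statement for weak solutions, included to show sharpness.

All cracks in this paper are prescribed, as in [4, 5]. We do not claim that they obey Griffith's criterion.

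## 2. Preliminaries

The statements of this section also hold for $\Omega=\mathbb R^d$.

For a fixed crack and $\mathbb V=0$, the solution is unique, lies in $C^0([0,T];V)\cap C^1([0,T];H)$, and satisfies the energy identity (see [11, Chapter 3]). Let $A\ge0$ be the self-adjoint operator of the form $a$. In the absence of loads,
$$\dot u(t)+i\sqrt A\,u(t)=e^{it\sqrt A}\big(u^1+i\sqrt A\,u^0\big), \tag{6}$$
and the norm of this vector is $|(u,\dot u)|$.

Given a partition $(\theta_k)$ of $[0,T]$, the associated *staircase crack* equals $\Gamma_{\theta_{k+1}}$ on $(\theta_k,\theta_{k+1}]$. Solving successively on these intervals gives a *staircase solution*. It satisfies (1) for all test functions of the original crack. Without loads, the staircase evolution is linear and preserves the seminorm $|\cdot|$.

The first lemma is the known existence result [5, 8, 13]. We recall its proof because we reuse the limiting argument.

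**Lemma 1.** *Let $\mathbb V=0$. For all data there is a solution such that, for a.e. $t$,*
$$e_u(t)\le C\Big(\|u^0\|_V+\|u^1\|+\|F(0)\|+\int_0^t(\|f\|+\|\dot F\|)\Big), \tag{7}$$
*where $C=C(T,\mathbb A)$. Without loads, it also satisfies $\mathcal E_u(t)\le|(u^0,u^1)|^2$.*

*Proof.* Staircase solutions satisfy
$$\tfrac12\mathcal E_u(t)=\tfrac12\mathcal E_u(0)+\big[(F,Eu)\big]_0^t+\int_0^t\big((f,\dot u)-(\dot F,Eu)\big),$$
which gives both bounds. Let the mesh tend to zero and take a weak-$*$ limit $u$. The bounds and (1) persist, and $u(t)\in\bigcap_{t'>t}V_{t'}$ for a.e. $t$. Since $V$ is separable, this intersection equals $V_t$ for all but countably many $t$. ∎

**Lemma 2.** *Let $u$ be a solution without loads, and let $\chi\in C_c^\infty(\mathbb R^d)$. Then $\chi u$ solves the problem without memory, with initial data $\chi u^0,\chi u^1$ and loads*
$$f=-(\mathbb AEu-\mathcal Ku)\nabla\chi,\qquad F=\chi\mathcal Ku+\mathbb A\big(E(\chi u)-\chi Eu\big).$$
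*This remains true if the domain, $\mathbb A$ and the crack are changed away from $\operatorname{supp}\chi$. Moreover,*
$$\|F(0)\|\le C\|u^0\|,\qquad\int_0^t(\|f\|+\|\dot F\|)\le C\int_0^te_u.$$

*Proof.* Test (1) with $\chi\varphi$, and note that $E(\chi u)-\chi Eu$ contains no derivatives of $u$. ∎

**Lemma 3.** *If the problem with $\mathbb V=0$ has a nonzero null solution $u_0$ with bounded energy, then so does the problem with any $\mathbb V$. If $u_0$ vanishes on $[0,t_*]$, so does the new solution.*

*Proof.* Let $u_{k+1}$ be given by Lemma 1 with $F=\mathcal Ku_k$ and all other data zero. Then $e_{u_{k+1}}(t)\le C\int_0^te_{u_k}$, and therefore
$$\sum_{k\ge1}e_{u_k}(t)\le Ce^{CT}\int_0^te_{u_0}.$$
Thus $u=\sum_{k\ge0}u_k$ converges to a bounded-energy null solution with memory, which vanishes on $[0,t_*]$ if $u_0$ does. If $u=0$, then $e_{u_0}(t)\le Ce^{CT}\int_0^te_{u_0}$, and Gronwall's lemma gives $u_0=0$. ∎

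The same series, started from the solution of Lemma 1, gives existence with memory for all data.

**Lemma 4.** *Fix a crack, and let $\lambda>0$ and $\psi\in D(\sqrt A)$. If*
$$|a(\psi,v)-\lambda(\psi,v)|\le\eta\big(a(v,v)^{1/2}+\sqrt\lambda\,\|v\|\big)\quad\text{for all }v\in D(\sqrt A),$$
*then $\|(\sqrt A-\sqrt\lambda)\psi\|\le2\eta$ and $\|e^{it\sqrt A}\psi-e^{it\sqrt\lambda}\psi\|\le2\eta|t|$.*

*Proof.* Take $v=(\sqrt A+\sqrt\lambda)^{-1}g$ with $\|g\|=1$. The left side is $|((\sqrt A-\sqrt\lambda)\psi,g)|$, and the right side is at most $2\eta$. The second bound follows from the spectral theorem. ∎

## 3. Proof of Theorem 1

By Lemma 3 we may assume $\mathbb V=0$.

The crack (2) cuts a thin needle out of the body. The needle is a chain of "rooms and passages", as in the classical examples of Courant and Hilbert. Rooms act as masses and passages as springs.

When the front rests at a suitable point of passage $j$, room $j$ resonates with the much smaller room $j+1$ and receives almost all of its energy. The front then advances while this energy is kinetic, which lowers the frequency of room $j$ at almost no cost. Room $j$ now resonates with room $j-1$, and the process repeats. The durations and the losses are summable, so energy arrives from $j=\infty$ in finite time.

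Inverse cascades are a known source of non-uniqueness for nonlinear equations; see Christ [2] and the references there. Here the equation is linear and the crack drives the cascade.

### 3.1. The needle

Let $\mathbf n=(1,0,\dots,0)$. In the scalar case put $\mathbf e=1$ and $S=\mathbf n$. In the elastic case put $\mathbf e=\mathbf n$ and $S=\mathbf n\otimes\mathbf n$. Define
$$Y=(\mathbb A(0)^{-1}S\cdot S)^{-1},\qquad Z=Y\mathbb A(0)^{-1}S.$$
Since $(Z-S)\cdot S=0$, there is a linear function $Bx'$ of $x'$ alone with $E(Bx')=Z-S$.

For $j\ge J$, where $J$ will be large, set
$$m_j=e^{-j^3},\qquad \ell_j=e^{-j^{5/2}},\qquad \omega_j=e^{2j^2},\qquad \delta_j=\sqrt{m_{j+1}/m_j}=e^{-(3j^2+3j+1)/2}.$$
Constants are independent of $j$ and $J$. A quantity is *negligible* if it is $O(e^{-\kappa j^{5/2}})$ for some $\kappa>0$. It remains negligible after multiplication by $e^{O(j^2)}$. The ratios of consecutive terms of all four sequences are $e^{O(j^2)}$.

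The rooms are $R_j=[2\ell_{j+1},\ell_j]$ and the passages are $P_j=[\ell_j,2\ell_j]$. We prescribe the cross-sectional area $\alpha=|B_1^{d-1}|\,h^{d-1}$. On $P_j$ let
$$\alpha=p_j:=m_j\omega_{j-1}^2\ell_j/Y.$$
Fix a smooth $\beta:[0,\infty)\to[0,1]$ equal to $1$ near $0$ and to $0$ on $[1,\infty)$. On $R_j$ let
$$\alpha=p_{j+1}\beta_-+p_j\beta_++q_j(1-\beta_--\beta_+), \tag{8}$$
where $\beta_-=\beta((x_1-2\ell_{j+1})/\ell_j^2)$ and $\beta_+=\beta((\ell_j-x_1)/\ell_j^2)$. The constant $q_j\sim m_j/\ell_j$ is chosen so that $\int_{R_j}\alpha=m_j$.

On $R_j\cup P_j$ we have $\alpha=m_je^{O(j^{5/2})}$ and, for each $k$, $|\alpha^{(k)}|\le m_je^{O(j^{5/2})}$. Hence
$$|h^{(k)}|\le C_ke^{-j^3/d}\ \text{ on }R_j\cup P_j,\qquad \int_{R_j}\frac{dx_1}\alpha\le\frac{\ell_j}{q_j}+\frac{2\ell_j^2}{p_{j+1}}\le\frac{\ell_j}{m_j}e^{O(j^2)}. \tag{9}$$
In particular, $h$ extends smoothly by zero to $x_1\le0$. Extend it as a smooth positive function beyond $2\ell_J$.

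The functions
$$g_j=m_j^{-1/2}\,\mathbf e\,\mathbf 1_{\{x_1\in R_j,\ |x'|<h(x_1)\}}$$
are orthonormal in $H$. The resting positions of the front will be
$$s_j=\ell_j+\frac{\omega_{j-1}^2}{(1-\delta_j^2)\,\omega_j^2}\,\ell_j\in P_j.$$
Let $A_j$ be the operator for the crack (2) with front at $s_j$, together with $K_{t_*}$.

### 3.2. Two approximate eigenfunctions

**Lemma 5.** *Let $\lambda_\pm=\omega_j^2(1\mp\delta_j)$. There are $\psi_\pm\in D(\sqrt{A_j})$ with*
$$\|\psi_\pm-(g_{j+1}\pm g_j)\|\le C\delta_{j+1} \tag{10}$$
*that satisfy the hypothesis of Lemma 4 with $\lambda=\lambda_\pm$ and $\eta=C\omega_j\delta_{j+1}$.*

*Proof.* Fix a sign and write $\lambda=\lambda_\pm$. We construct a displacement $\psi$ and a stress $\sigma$ with $\sigma\approx\mathbb AE\psi$ and $-\operatorname{div}\sigma\approx\lambda\psi$.

*Step 1: the two-mass system.* Put $P'=[\ell_j,s_j]$. The passages $P_{j+1}$ and $P'$ have lengths $\ell_je^{O(j^2)}$ and stiffnesses
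$$k=\frac{Yp_{j+1}}{\ell_{j+1}}=m_{j+1}\omega_j^2,\qquad k'=\frac{Yp_j}{s_j-\ell_j}=(m_j-m_{j+1})\omega_j^2.$$
The numbers $\xi=m_{j+1}^{-1/2}$ and $\zeta=\pm m_j^{-1/2}$ satisfy
$$k(\xi-\zeta)=\lambda m_{j+1}\xi,\qquad k(\zeta-\xi)+k'\zeta=\lambda m_j\zeta. \tag{11}$$
Let $U(x_1)$ be the continuous function equal to $\xi$ on $[0,\ell_{j+1}]$, to $\zeta$ on $R_j$ and to $0$ on $[s_j,\infty)$, and affine on the two passages.

*Step 2: the axial force.* The force at the mouth of the needle must be absorbed by the uncracked material. For this purpose we use a fictitious room $G=[s_j,s_j+\ell_j]$.

Let $\tilde\alpha=\alpha$ for $x_1\le s_j$. On $G$, define $\tilde\alpha$ by the recipe (8), with both end values equal to $p_j$ and with $\int_G\tilde\alpha=m_j/\ell_j$. Let $\tilde h$ be the corresponding radius. The bound on the derivatives and the final integral bound in (9) also hold on $G$. The tube
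$$\mathcal T=\{2\ell_{j+2}<x_1<s_j+\ell_j,\ |x'|<\tilde h(x_1)\}$$
is a Lipschitz domain in $\Omega$, disjoint from the crack. It lies over $R_{j+1}$, $P_{j+1}$, $R_j$, $P'$ and $G$.

Define a Lipschitz function $N(x_1)$ by $N(2\ell_{j+2})=0$ and
$$N'=-\lambda\alpha U\ \text{ on }R_{j+1}\cup R_j,\qquad N'=0\ \text{ on }P_{j+1}\cup P',\qquad N'=\frac{k'\zeta\ell_j}{m_j}\,\tilde\alpha\ \text{ on }G.$$
By (11), $N=k(\zeta-\xi)$ on $P_{j+1}$ and $N=-k'\zeta$ on $P'$. Thus $N=Y\alpha U'$ on both passages, and $N(s_j+\ell_j)=0$. Also $N^2\le m_je^{O(j^2)}$.

The following estimates hold in $L^2(\mathcal T)$.

- **(a)** $\|U'\|\le C\omega_j$, because $Y\|U'\|^2=k(\xi-\zeta)^2+k'\zeta^2=2\lambda$.
- **(b)** $N/\tilde\alpha-YU'$ is negligible. It vanishes over the passages. Over the three rooms its squared norm is $\int N^2/\tilde\alpha\le\ell_je^{O(j^2)}$, by (9).
- **(c)** The restriction of $U$ to the passages is negligible, because their volume is $m_j\ell_j^2e^{O(j^2)}$.
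- **(d)** $N'/\tilde\alpha+\lambda U$ is negligible. It vanishes over $R_{j+1}\cup R_j$ and is controlled by (c) over the passages. Over $G$ its squared norm is $(k'\zeta)^2\ell_j/m_j\le\ell_j\omega_j^4$.

*Step 3: the stress.* The vector field $b=(1,\,x'\tilde h'/\tilde h)$ is tangent to the lateral boundary of $\mathcal T$. Direct computation gives
$$\operatorname{div}(b/\tilde\alpha)=0,\qquad (b\cdot\nabla)b=(0,\,x'\tilde h''/\tilde h),\qquad |b-\mathbf n|\le|\tilde h'|.$$
In the scalar case put $\sigma=Nb/\tilde\alpha$, so that $\operatorname{div}\sigma=N'b/\tilde\alpha$. In the elastic case put $\sigma=N\,b\otimes b/\tilde\alpha$, so that
$$\operatorname{div}\sigma=\frac{N'b+N(b\cdot\nabla)b}{\tilde\alpha}.$$
By (9) and (a)–(d), both
$$\sigma-YU'S\qquad\text{and}\qquad\operatorname{div}\sigma+\lambda U\mathbf e \tag{12}$$
are negligible in $L^2(\mathcal T)$.

The field $\sigma$ is Lipschitz, and its normal component vanishes on all of $\partial\mathcal T$. Every $v\in D(\sqrt{A_j})$ belongs to $H^1(\mathcal T)$. In the elastic case this follows from Korn's inequality, whose constant plays no role. Therefore
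$$\int_{\mathcal T}\sigma\cdot Ev=-\int_{\mathcal T}\operatorname{div}\sigma\cdot v. \tag{13}$$

*Step 4: the displacement.* On each of the two passages let $W=U'\min\{1,\ell_j^{-2}\varrho\}$, where $\varrho$ is the distance to the ends of that passage. Let $W=0$ elsewhere. Put
$$\psi=U(x_1)\mathbf e+W(x_1)Bx'\quad\text{in }\{0<x_1<s_j,\ |x'|<h(x_1)\},$$
and $\psi=0$ outside this set. The function $\psi$ is constant near the cusp of the needle and vanishes at its mouth. Hence $\psi\in D(\sqrt{A_j})$. Its strain is supported over the two passages, where
$$|E\psi-U'Z|\le C|W-U'|+Ch\,\ell_j^{-2}|U'|.$$

The right side is negligible in $L^2$. This follows from (a) and (9), since $W\ne U'$ only on a fraction at most $\ell_je^{O(j^2)}$ of each passage. Moreover $|\mathbb A-\mathbb A(0)|\le C\ell_j$ on $\mathcal T$, and $\mathbb A(0)Z=YS$. With (12), we conclude that $\mathbb AE\psi-\sigma$ and $\operatorname{div}\sigma+\lambda\psi$ are negligible in $L^2(\mathcal T)$.

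The part of the needle outside $\mathcal T$ has volume at most $2m_{j+2}$, and $\psi=\xi\mathbf e$ there. The norm of $\psi$ on that part is thus at most $\sqrt2\,\delta_{j+1}$. Together with (c) and the negligibility of $WBx'$, this proves (10). Finally, (13) gives
$$|a(\psi,v)-\lambda(\psi,v)|\le(\text{negligible})\,\|Ev\|+C\lambda\delta_{j+1}\|v\|.\qquad∎$$

### 3.3. The cascade

**Resting phase.** Put $\nu_\pm=\sqrt{\lambda_\pm}$, so that $\nu_--\nu_+\sim\omega_j\delta_j$. Let $\tau_j$ be a multiple of $2\pi/\nu_+$ nearest to $\pi/(\nu_--\nu_+)$. Then
$$e^{i\tau_j\nu_+}=1,\qquad|e^{i\tau_j\nu_-}+1|\le C\delta_j,\qquad\tau_j\le\frac C{\omega_j\delta_j}\le e^{-j^2/2+Cj}.$$
Up to errors $C\delta_{j+1}$, we have $g_{j+1}=\frac12(\psi_++\psi_-)$ and $g_j=\frac12(\psi_+-\psi_-)$. Lemmas 4 and 5 give
$$\big\|e^{i\tau_j\sqrt{A_j}}g_{j+1}-g_j\big\|\le C\Big(\delta_j+\frac{\delta_{j+1}}{\delta_j}\Big)\le Ce^{-3j}. \tag{14}$$
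By (6), resting at $s_j$ for time $\tau_j$ sends the state $(0,g_{j+1})$ to within $Ce^{-3j}$ of $(0,g_j)$.

**Moving phase.** Put $\phi_j=\frac12(\psi_+-\psi_-)$. Then $\|\phi_j-g_j\|\le C\delta_{j+1}$ and $a(\phi_j,\phi_j)\le C\omega_j^2$. Once the front has reached $s_j$, the function $\phi_j$ stays admissible. From that time on, every unloaded staircase solution with $\mathcal E_u=1$ satisfies
$$\Big|\frac d{dt}(\dot u,\phi_j)\Big|=|a(u,\phi_j)|\le C\omega_j. \tag{15}$$
Suppose such a solution starts from $(0,g_j)$. After time $e^{-3j^2}$, however the front has advanced,
$$|(u,\dot u)-(0,g_j)|^2=2-2(\dot u,g_j)\le C\big(\delta_{j+1}+\omega_je^{-3j^2}\big)\le Ce^{-j^2}. \tag{16}$$

**The law of motion.** For $j>J$ put
$$t_j=t_*+\sum_{i\ge j}\big(\tau_i+e^{-3i^2}\big).$$
Let $s=s_j$ on $[t_{j+1},t_{j+1}+\tau_j]$. On $[t_{j+1}+\tau_j,t_j]$, let $s$ increase from $s_j$ to $s_{j-1}$ along a rescaled copy of a fixed smooth step. Put $s=0$ for $t\le t_*$ and $s=s_J$ for $t\ge t_{J+1}$.

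On $[t_{j+1},t_j]$ we have $|s^{(k)}|\le C_k\ell_{j-1}e^{3kj^2}$, which tends to $0$ for every $k$. Thus $s\in C^\infty(\mathbb R)$. For large $J$ we have $t_{J+1}<T$, and property 1 holds.

**The null solution.** For $n>J$, choose a partition of mesh at most $1/n$ that contains $t_n$ and the endpoints of all later phases. Let $u_n=0$ on $[0,t_n]$. After $t_n$, let $u_n$ be the staircase solution starting from $(0,g_n)$. Then $\mathcal E_{u_n}\le1$, and for every test function
$$\int_0^T\big[a(u_n,\varphi)-(\dot u_n,\dot\varphi)\big]dt=(g_n,\varphi(t_n)).$$
The right side tends to $0$, since $g_n\rightharpoonup0$ and $\varphi(t_n)\to\varphi(t_*)$ in $H$. As in Lemma 1, a subsequence converges weakly-$*$ to a bounded-energy null solution $u$. It vanishes on $[0,t_*]$.

It remains to show that $u\ne0$. The staircase evolution is a linear isometry, so the errors (14) and (16) add. For all $n>j$,
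$$|(u_n(t_j),\dot u_n(t_j))-(0,g_j)|\le C\sum_{i\ge j}e^{-3i}.$$
Fix $j$ so large that $(\dot u_n(t_j),\phi_j)\ge\frac34$ for all $n>j$. By (15), $(\dot u_n,\phi_j)\ge\frac12$ on a time interval independent of $n$. This inequality passes to the limit, so $u\neq0$. ∎

**Remark.** The proof also applies if the moving phases are omitted, so that the front jumps from $s_j$ to $s_{j-1}$. We use this variant next.

## 4. Proof of Theorem 2

Assume $0\in\Omega$. We first construct a crack $K_t\subset\{x_1\le0\}$ that concentrates energy at the origin as $t\uparrow t_*$. The needle then emits that energy, and it can do so in more than one way.

**The concentrating crack.** Let $r_j=e^{-j^2}$ and define
$$D_j=(-r_j,0)\times(0,r_j),\qquad I_j=(-\tfrac12r_j-r_j^2,\,-\tfrac12r_j),\qquad S_j=I_j\times(-r_j,0].$$
Call $I_j\times\{0\}$ the *top* of the strip $S_j$, and $I_j\times\{-r_j\}$ its *foot*. For large $J$, let $K_0$ be the boundary of $D_{J-1}\cup\bigcup_{j\ge J}S_j$ with all the feet removed.

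*Configuration $(n,j)$*, where $n\in\{j-1,j\}$, means that the square $D_n$ is attached to the body only through the strips $S_i$, $i\ge j$. The crack $K_0$ is in configuration $(J-1,J)$. We pass from $(j-1,j)$ to $(j,j)$ by cutting $\partial D_j\cap D_{j-1}$, and from $(j,j)$ to $(j,j+1)$ by cutting the top of $S_j$.

In configuration $(n,j)$ we wait for time $\pi/(2\sqrt\lambda)$, where $\lambda=r_j/r_n^2\ge1$. The waiting times have a finite sum $t_*$, and $t_*<T$ for large $J$. The cuts have finite total length and accumulate only at the origin. For $t\ge t_*$ let $K_t=\bigcup_{t'<t_*}K_{t'}$.

**An approximate eigenfunction.** In configuration $(n,j)$, let $\psi=1$ on $D_n$, let $\psi=1+x_2/r_i$ on $S_i$ for $i\ge j$, and let $\psi=0$ elsewhere. Denoting averages by bars, for admissible $v$ we have
$$\int_{S_j}\nabla\psi\cdot\nabla v-\lambda\int_{D_n}\psi v=r_j\big(\bar v_{\rm top}-\bar v_{D_n}-\bar v_{\rm foot}\big).$$
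If $Q$ is a square of side $r$ and $M$ is a segment of length $w\le r/2$ in one of its sides, then
$$|\bar v_M-\bar v_Q|\le C\log(r/w)\,\|\nabla v\|_{L^2(Q)}.$$
To see this, apply the scale-invariant trace and Poincaré inequalities along a chain of nested squares whose sides at most double.

Apply this bound to the top of $S_j$ with $Q=D_n$. Apply it to the foot with the uncracked square $Q=(-r_j,\varrho-r_j)\times(-r_j-\varrho,-r_j)$, where $\varrho>0$ is small and fixed. Estimating the remaining terms by Cauchy–Schwarz gives
$$\begin{aligned}|a(\psi,v)-\lambda(\psi,v)|&\le C\big(j^2r_j+r_{j+1}^{1/2}\big)\|\nabla v\|+C\big(r_j+\lambda r_j^{3/2}\big)\|v\|\\&\le Ce^{-j}\sqrt{r_j}\,\big(\|\nabla v\|+\sqrt\lambda\,\|v\|\big).\end{aligned}$$

Put $f_n=r_n^{-1}\mathbf 1_{D_n}$, so that $\|\psi/r_n-f_n\|\le C\sqrt{r_j}$. By Lemma 4, the following statements hold up to errors $Ce^{-j}$. In the representation (6), the states $(0,f_n)$ and $(\psi/\sqrt{r_j},0)$ correspond to $\psi/r_n$ and $i\psi/r_n$. Waiting multiplies these vectors by $i$. Thus waiting acts by
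$$(0,f_n)\mapsto(\psi/\sqrt{r_j},0),\qquad(\psi/\sqrt{r_j},0)\mapsto(0,-f_n).$$
The functions $\psi$ for configurations $(j-1,j)$ and $(j,j)$ have the same gradient, so they are at distance zero in the seminorm. These two configurations together therefore send $(0,f_{j-1})$ to within $Ce^{-j}$ of $(0,-f_j)$.

**Concentration.** Let $v$ be the solution on $[0,t_*)$ with initial data $(0,f_{J-1})$. It has $\mathcal E_v=1$. For large $J$, there are times increasing to $t_*$ at which $\dot v$ is within $\frac12$ of $\pm f_j$. Since $f_j\rightharpoonup0$, the velocity has no strong limit at $t_*$.

However, $v$ is Lipschitz in $H$ and $\dot v$ is Lipschitz in $V_0^*$. So $(v,\dot v)$ has a weak limit $(v^0,v^1)\in V_{t_*}\times H$. As the convergence is not strong, $|(v^0,v^1)|<1$.

**Emission.** After $t_*$, add the needle with jumping front from the Remark, and let $u$ be its nonzero null solution. Continue $v$ from $(v^0,v^1)$ by Lemma 1.

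On each interval $[t,T]$ with $t>t_*$, the crack changes only finitely often. Hence every unloaded solution has constant energy on $(t_*,T]$. For $v+\beta u$, this constant is a quadratic polynomial in $\beta\in\mathbb R$. Its leading coefficient is positive, and its value at $\beta=0$ is less than $1$. It therefore equals $1$ for two distinct values of $\beta$. These give two distinct solutions with the first property in Theorem 2.

**Local conservation.** Let $w$ be either solution, and put $\mathfrak e=\frac12(\dot w^2+|\nabla w|^2)$. While the crack is fixed, for smooth $\chi$ we have
$$\frac d{dt}\int\chi\mathfrak e=-\int\dot w\,\nabla w\cdot\nabla\chi.$$
For data in $D(A)\times D(\sqrt A)$ this follows by testing with $\chi\dot w$, and in general by density. The density $\mathfrak e$ is continuous in $L^1$ at every cutting time other than $t_*$.

Away from the origin the crack is fixed for $t$ near $t_*$. By Lemma 2 and the theory for fixed cracks, $\mathfrak e$ is continuous at $t_*$ in $L^1(\Omega\setminus B_r)$ for every $r>0$. Its total mass is the same before and after $t_*$. Hence $\int\chi\mathfrak e$ has equal one-sided limits at $t_*$, and the conservation law holds across $t_*$. ∎

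## 5. Proof of Theorem 3

Instead of freezing the crack, we build a test function from space-time translates of the solution that remain admissible.

**Proposition 6.** *Let $\mathbb A_0$ be constant and $0<c<c_R=c_R(\mathbb A_0)$. There is $\epsilon>0$ with the following property. Suppose that $\Omega=\mathbb R^d$, $\mathbb V=0$, the crack is given globally by (4)–(5), and*
$$\|\mathbb A-\mathbb A_0\|_{W^{1,\infty}}+\|\nabla\gamma\|_{W^{1,\infty}}\le\epsilon.$$
*Then every null solution vanishes.*

*Proof.* **Step 1: reduction.** Let $u$ be a null solution and $T'<T$. Extend the crack as a constant for $t<0$ and for $t>T$. Multiply $u$ by a smooth function of time equal to $1$ on $[0,T']$ and to $0$ near $T$. This produces a load $f\in L^2$ supported in $[T',T]$. Subtract the solution of Lemma 1 with that load, continued with the fixed crack.

The result is a null solution on $[0,\infty)$ that agrees with $u$ on $[0,T']$ and grows at most linearly. It suffices to show that this solution vanishes. We call it $u$ again and extend it by zero to $t<0$.

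By Korn's inequality, $u(t)$ is in $H^1$ on each side of the graph of $\gamma$. Flatten the graph by the volume-preserving map $x_d\mapsto x_d-\gamma$. The form becomes
$$a_0(u,\varphi)+(b\nabla u,\nabla\varphi),$$
where $a_0$ is the form of $\mathbb A_0$, the tensor $b(x)$ is real and symmetric, and $\|b\|_{W^{1,\infty}}\le C\epsilon$.

Let $X$ be the closed subspace of $H^1(\mathbb R_t\times\{x_d\ne0\})$ consisting of the functions whose jump across $x_d=0$ vanishes a.e. on $\{x_1>s\}$. Then $w=e^{-t}u\in X$. Take the unitary Fourier transform in $(t,x_1)$, with dual variables $(\omega,\xi)$, and put $p=1+i\omega$. Testing with $e^{-t}\psi$, which is allowed after truncation and mollification over past times, gives
$$\int p^2\,\hat w\cdot\overline{\hat\psi}+\int_{\mathbb R}\big[a_0(w,\psi)+(b\nabla w,\nabla\psi)\big]dt=0\qquad\text{for all }\psi\in X. \tag{17}$$

**Step 2: multipliers that preserve $X$.** Since the crack increases, $X$ is invariant under $\psi\mapsto\psi(t-y,x)$ for $y\ge0$. Hence it is invariant under the multiplier $1/p$. By (5), it is also invariant under
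$$\psi\mapsto\psi(t+\kappa y,\,x_1+y,\,x'),\qquad y\ge0,\quad|\kappa|\le1/c. \tag{18}$$
Indeed, $x_1+y\le s(t+\kappa y,\cdot)$ implies $x_1\le s(t,\cdot)$.

Fix $c'\in(c,c_R)$. Choose a smooth even $\eta:\mathbb R\to[0,1]$ with $\eta=0$ on $[-1/c',1/c']$ and $\eta=1$ outside $(-1/c,1/c)$. Put $\theta=\frac\pi2(1-\eta^2)$. Then $\sqrt{\cos\theta}-1\in C_c^\infty(\mathbb R)$. The function $\Theta(y)=\int\theta(\kappa)e^{i\kappa y}d\kappa$ is real, even and Schwartz. Define
$$L(\omega,\xi)=\frac{i\omega}\pi\int_0^\infty\Theta(\omega y)e^{i\xi y}dy=\frac{i\operatorname{sgn}\omega}\pi\int_0^\infty\Theta(y)e^{iy\xi/|\omega|}dy.$$

This bounded multiplier preserves $X$. To see this, truncate the first integral to $[0,n]$ and replace $i\omega$ by $n(1-e^{-i\omega/n})$. The resulting operator is a backward time difference of a superposition of the translations (18), so it preserves $X$. The symbols are bounded by $\|\Theta\|_{L^1}$ and converge a.e. to $L$. The operators therefore converge strongly in $H^1$.

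It follows that $m=e^L$ preserves $X$. Fourier inversion gives $\operatorname{Im}L=\operatorname{sgn}(\omega)\,\theta(\xi/|\omega|)$. Hence
$$m=r+i\operatorname{sgn}(\omega)\rho,\qquad r=e^{\operatorname{Re}L}\cos\theta\ge0,\qquad\rho=e^{\operatorname{Re}L}\sin\theta\ge0.$$
Here $r+\rho\ge c_1$ for some $c_1>0$, and $r=0$ unless $|\omega|\le c'|\xi|$. The multiplier we use is
$$\mu=m+\frac{m+c_1}{6p},$$
and it preserves $X$.

**Step 3: positivity.** We have
$$\operatorname{Re}\mu=r+\frac{r+c_1+|\omega|\rho}{6|p|^2}\ge c_2\Big(r+\frac1{|p|}\Big) \tag{19}$$
for some $c_2>0$. We also have
$$\begin{aligned}\operatorname{Re}(\bar\mu p^2)&=r(1-\omega^2)+2|\omega|\rho+\frac{(r+c_1)(1-3\omega^2)+|\omega|\rho(3-\omega^2)}{6|p|^2}\\&\ge-r\omega^2+\tfrac12r+|\omega|\rho-\tfrac12c_1\min\{1,|\omega|\}\\&\ge-r\omega^2\ \ge\ -c'^2\xi^2\operatorname{Re}\mu.\end{aligned}$$

Take $\hat\psi=\mu\hat w$ in (17), and define $z$ by $\hat z=(\operatorname{Re}\mu)^{1/2}\hat w$. The real part of the first two terms of (17) is at least
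$$\int_{\mathbb R}\big[a_0(z,z)-c'^2\|\partial_1z\|^2\big]dt\ge\Big(1-\frac{c'^2}{c_R^2}\Big)\int_{\mathbb R}a_0(z,z)\,dt\ge c_3\int_{\mathbb R}\|\nabla z\|^2dt. \tag{20}$$
We used (3) in both half-spaces, which are exchanged by $x\mapsto-x$. We also used Korn's inequality in a half-space, which by scaling has no lower-order term.

**Step 4: the variable coefficients.** Let $\mathcal W$ be the Banach algebra of functions $k(\zeta)=\int e^{iy\zeta}d\nu(y)$ with $\int(1+|y|)\,d|\nu|<\infty$. It is closed under conjugation and contains the constants and $C_c^\infty(\mathbb R)$. For each sign of $\omega$, $L$ belongs to $\mathcal W$ as a function of $\zeta=\xi/|\omega|$. Hence so do $\rho$ and $\sqrt r=e^{\operatorname{Re}L/2}\sqrt{\cos\theta}$.

For fixed $\omega$, the multiplier $k(\xi/|\omega|)$ is the $\nu$-integral of the translations in $x_1$ by $y/|\omega|$. The commutator of such a translation with $b$ has norm at most $C\epsilon\min\{1,|y/\omega|\}$. So, as operators on $L^2(\mathbb R^d)$,
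$$\|[\rho,b]\|+\|[\sqrt r,b]\|\le C\epsilon/|p|.$$

Let $G$ be the Fourier transform of $\nabla w$ in time, at frequency $\omega$. Since $b$, $\rho$ and $\sqrt r$ are self-adjoint,
$$|\operatorname{Re}(bG,i\rho G)|=\tfrac12|([\rho,b]G,G)|,\qquad(bG,rG)=(b\sqrt rG,\sqrt rG)+([\sqrt r,b]G,\sqrt rG).$$
Together with $|\mu-m|\le C/|p|$, this gives
$$|\operatorname{Re}(bG,\mu G)|\le C\epsilon\big(\|\sqrt rG\|^2+|p|^{-1}\|G\|^2\big).$$
By (19), the integral of the right side over $\omega$ is at most $C\epsilon\int\|\nabla z\|^2dt$. If $C\epsilon<c_3$, then (17) and (20) force $z=0$. Hence $u=0$. ∎

*Proof of Theorem 3.* Existence was noted after Lemma 3. For uniqueness we localize and, as in [4], treat the memory term as a load.

Let $u$ be a null solution, and let $t_0$ be the largest time such that $u=0$ on $[0,t_0]$. Suppose $t_0<T$. We claim that each $x_0\in\overline\Omega$ has a neighbourhood in which, for $t$ near $t_0$, the crack and the coefficients agree with those of a memoryless model problem that has uniqueness.

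In case (i), take the fixed crack $\Gamma_{t_0}$. In case (ii), put $\mathbb A_0=\mathbb A(x_0)$ and multiply $\mathbb A-\mathbb A_0$ and $\gamma$ by cutoffs at a small scale $\varrho$. After the dilation $(t,x)\mapsto(t,x)/\varrho$, the norms in Proposition 6 are $O(\varrho)$. This proves the claim.

Choose a finite smooth partition of unity $(\chi_i)$ on $\overline\Omega$ subordinate to these neighbourhoods. By Lemma 2, for some $\delta>0$ each $\chi_iu$ solves its model problem on $[0,t_0+\delta]$. The shape of the crack at earlier times is irrelevant, since $u=0$ on $[0,t_0]$. By uniqueness, $\chi_iu$ is the solution given by Lemma 1. Summing (7) over $i$ yields
$$e_u(t)\le C\int_0^te_u\qquad\text{for a.e. }t<t_0+\delta.$$
Gronwall's lemma gives $u=0$ on $[0,t_0+\delta]$, a contradiction. ∎

## 6. Proof of Theorem 4

By Lemma 3 we may assume $\mathbb V=0$. Rescale time so that $c_S=1$. Then $\mathbb AE=2E+(c_P^2-2)(\operatorname{tr}E)I$ with $c_P>1$. The Rayleigh function
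$$R(c)=(2-c^2)^2-4\sqrt{1-c^2}\sqrt{1-c^2/c_P^2}$$
has $c_R$ as its only zero in $(0,1)$ and is positive on $(c_R,1)$; see [9]. We construct a growing solution $e^tW(x_1-ct,x_2)$ in the whole plane by the Wiener–Hopf method.

**The half-plane symbol.** For $\xi\in\mathbb R$ put
$$p=1-ic\xi,\qquad\alpha=\sqrt{\xi^2+p^2/c_P^2},\qquad\beta=\sqrt{\xi^2+p^2},\qquad q=2\xi^2+p^2.$$
Since $0<c<1$, the numbers $|p|$, $|\alpha|$, $|\beta|$, $\operatorname{Re}\alpha$ and $\operatorname{Re}\beta$ are all comparable to $1+|\xi|$. For $y\ge0$ define
$$w(\xi,y)=\frac{q\,(-i\xi,\alpha)\,e^{-\alpha y}+2i\xi\alpha\,(\beta,i\xi)\,e^{-\beta y}}{\alpha p^2}.$$
Direct computation shows that $z=e^{i\xi x_1}w(\xi,x_2)$ solves $p^2z=\operatorname{div}\mathbb AEz$ in $x_2>0$. On $x_2=0$ we have $w_2=1$, the shear stress vanishes, and the normal stress is $-\Lambda(\xi)e^{i\xi x_1}$, where
$$\Lambda(\xi)=\frac{q^2-4\xi^2\alpha\beta}{\alpha p^2}.$$

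Integration by parts in $x_2$ gives $\Lambda=\int_0^\infty(p^2|z|^2+\mathbb AEz\cdot\overline{Ez})\,dx_2$. Therefore
$$\operatorname{Im}\Lambda=-2c\xi\int_0^\infty|w|^2dy,\qquad\Lambda(0)>0.$$
Near $\xi=\pm\infty$, the quotient $\Lambda/|\xi|$ is a smooth function of $1/|\xi|$. Its limit is $-C_0$, where
$$C_0=\frac{R(c)}{c^2\sqrt{1-c^2/c_P^2}}>0.$$
So $\Lambda$ never vanishes, and its argument runs from $\pi$ at $-\infty$ to $-\pi$ at $+\infty$. Consequently
$$\Lambda=C_0(1-i\xi)^{3/2}(1+i\xi)^{-1/2}e^{g},\qquad g\in H^1(\mathbb R).$$

**The growing solution.** Use the convention $\hat k(\xi)=\int e^{-ix\xi}k(x)\,dx$. Since $g\in H^1$, we have $g=\hat k$ with $k\in L^1$. Write $k=k_-+k_+$, with $k_\pm$ supported in $\{\pm x\ge0\}$. Define
$$\hat\phi=(1-i\xi)^{-3/2}e^{-\hat k_-},\qquad\hat\tau=\Lambda\hat\phi=C_0(1+i\xi)^{-1/2}e^{\hat k_+}.$$
Then $0\ne\phi\in H^{1/2}(\mathbb R)$ is supported in $(-\infty,0]$, and $\tau\in H^{-1/2}(\mathbb R)$ is supported in $[0,\infty)$.

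For $x_2>0$, let $W$ have Fourier transform $\hat\phi(\xi)w(\xi,x_2)$ in $x_1$. Extend $W_1$ evenly and $W_2$ oddly in $x_2$. The function $W$ is real and lies in $H^1$ of both half-planes. Its jump $(0,2\phi)$ is supported on the negative axis.

Put $u(t,x)=e^tW(x_1-ct,x_2)$. It solves the equation in both half-planes. In the weak formulation, the boundary terms reduce to the pairing of $e^t\tau(\cdot-ct)$ with the jump of $\varphi_2(t)$. That jump lies in $H^{1/2}$ and is supported in $(-\infty,ct]$. It is the limit of its left translates, so the pairing vanishes. Thus $u$ is a solution in the cracked plane.

**Localization.** Take $\chi\in C_c^\infty(\Omega)$ equal to $1$ near $0$, and put $u_n(t,x)=\chi(x)u(nt,nx)$. The crack is invariant under this scaling. By Lemma 2, $u_n$ is a solution in $\Omega$ with loads $f_n,F_n$. Locally uniformly in $\sigma\ge0$,
$$e_{u_n}(\sigma/n)\to e^\sigma\big(\|Eu(0)\|+\|\dot u(0)\|\big),\qquad\|F_n(0)\|+\int_0^{\sigma/n}(\|f_n\|+\|\dot F_n\|)\to0.$$
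Choose $\sigma$ with $e^\sigma$ larger than the constant in (7). For large $n$, the solution $u_n$ violates (7) on a time interval around $\sigma/n$. Its difference from the solution of Lemma 1 with the same data is a nonzero null solution with bounded energy. ∎
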